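\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Av}{\mathcal A}

\begin{document}

\title{\bf Bressan's Mixing Bound for Newtonian Flows With Forces of Bounded Variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An incompressible flow whose velocity gradient lies in $L^p$, $p>1$, separates typical trajectories at most exponentially fast. This estimate of Crippa and De Lellis does not reach fields of bounded variation (BV), the setting of Bressan's mixing conjecture. We prove it for Newton's equation $\ddot x=F(t,x)$ with a BV force, in every dimension and with no regularity in time. More generally, all derivatives of the velocity field below the block diagonal may be measures, provided the others lie in $L^p$. The logarithm of the local Lipschitz constant of the flow is bounded in $L^q$, for some $q>1$, by a quantity at most linear in these norms. For Newton's equation it grows like the square root of the total variation of the force, and an example shows that this order is attained. We deduce Bressan's logarithmic lower bound on the cost of mixing for these fields, and a linear stability estimate. The proof combines a covering lemma for tubes around trajectories with a subdivision of time in which shorter windows are measured in more anisotropic norms.
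\end{abstract}

\section{Introduction}

Vector fields that are not Lipschitz can still generate a well-defined flow for almost every initial point. DiPerna and Lions \cite{DL} proved this for Sobolev fields with bounded divergence. Bouchut \cite{Bouchut} treated the kinetic fields
\begin{equation}\label{eq:newton}
b(t,x,v)=(v,F(t,x))
\end{equation}
with $F$ of bounded variation, and Ambrosio \cite{Ambrosio} extended the theory to all BV fields with bounded divergence. The class \eqref{eq:newton} contains Hamiltonian motion in any Lipschitz convex potential, differentiable or not.

For Sobolev fields there is also a quantitative theory. Following Ambrosio, Lecumberry and Maniglia \cite{ALM}, Crippa and De Lellis \cite{CDL} showed that the flow $X_t$ of an incompressible field with gradient in $L^1_tL^p$, $p>1$, satisfies
\begin{equation}\label{eq:two}
e^{-g(z)-g(z')}\le\frac{|X_t(z)-X_t(z')|}{|z-z'|}\le e^{g(z)+g(z')}
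\qquad(z\ne z',\ 0\le t\le T),
\end{equation}
with $\|g\|_p\le C\int_0^T\|Db\|_p\,dt$. This two-point form is from \cite{BN}. As a consequence, mixing a half-torus down to scale $\varepsilon$ costs at least $c\log(1/\varepsilon)$ in that norm. Bressan \cite{Bressan} conjectured the same lower bound for $p=1$. The argument of \cite{CDL} breaks down there because the maximal operator is unbounded on $L^1$.

Several partial results are known at the endpoint. Had\v{z}i\'c, Seeger, Smart and Street \cite{HSSS} obtain the mixing bound for gradients in the Hardy space, and Cooperman \cite{Cooperman} for planar fields that are shears at each time. Bonicatto and Marconi \cite{BM} prove a Lusin--Lipschitz estimate for steady planar fields, with a constant that is not controlled by the total variation. For general BV fields, the flow is differentiable in measure \cite{BDN}, and there are stability and mixing estimates with much weaker rates \cite{Nguyen,HS}. Superexponential mixing has very recently been reported by Bou-Rabee and Cooperman \cite{BRC}, so some structural assumption appears to be needed. For the fields \eqref{eq:newton}, Champagnat and Jabin \cite{CJ} give quantitative estimates when $F$ is steady, bounded and in $H^{3/4}$, which excludes jumps. Bohun, Bouchut and Crippa \cite{BBC} allow measure derivatives and prove compactness and stability. To our knowledge, neither \eqref{eq:two} with a linear bound on $g$ nor the logarithmic mixing bound was known for Bouchut's class in general dimension.

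\subsection{Contributions}

\begin{itemize}
\item Theorem \ref{thm:main} proves \eqref{eq:two} when the blocks of $Db$ strictly below the diagonal are measures and the remaining blocks lie in $L^p$. The bound on $g$ is at most linear in the norms of these blocks.
\item Theorem \ref{thm:mix} deduces the logarithmic mixing bound. This settles Bressan's conjecture for Newtonian fields in every dimension. We do not prove it for arbitrary BV fields.
\item Theorem \ref{thm:stab} shows that the flow depends linearly on $L^1$ perturbations of the field, outside a set of small measure.
\item For a steady BV force, the exponential rate is at most $C\sqrt{1+\|DF\|_1}$. The square root in Theorem \ref{thm:main} cannot be improved (Example \ref{ex:sharp}).
\end{itemize}

Section \ref{sec:prelim} recalls regular Lagrangian flows and states the covering lemma. Section \ref{sec:main} contains the main results, Section \ref{sec:ex} the examples, and Sections \ref{sec:disc} and \ref{sec:concl} discuss their scope. The longer proofs are given in full in Supplementary Material \ref{app}.

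\subsection{Frequently Used Notation}

Fields, scalar functions and exceptional sets are periodic with respect to a full-rank lattice $\Gamma\subset\R^n$. Flows are maps of $\R^n$ commuting with translations by $\Gamma$, and distances are Euclidean. We write $m$ for Lebesgue measure on a period cell, normalized to mass one, and $\|\cdot\|_p$ for the norm of $L^p(m)$. For a measure, $\|\cdot\|_1$ is the total variation per unit volume. In Lemmas \ref{lem:chain}--\ref{lem:window} and Theorems \ref{thm:main} and \ref{thm:stab}, no constant depends on $\Gamma$ or $T$.

Fix $1<p<\infty$ and a splitting $\R^n=\R^{n_1}\times\dots\times\R^{n_k}$ with $k\ge2$. Write $z=(z_1,\dots,z_k)$ and $b=(b_1,\dots,b_k)$, and let $D_jb_i$ be the derivative of $b_i$ in $z_j$. Matrices carry the Frobenius norm. For a time interval $I$, set
\[
A_I=\int_I\Big\|\sum_{i\le j}|D_jb_i|\Big\|_p\,dt,
\qquad
K_I=\int_I\sum_{i>j}\|D_jb_i\|_1\,dt .
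\]
We write $A=A(b)$ and $K=K(b)$ when $I=[0,T]$. The average of $u$ over the ball $B_r(z)$ is $\Av_ru(z)$, and $Mu=\sup_{r>0}\Av_r|u|$.

\section{Regular Lagrangian Flows and Tubes Around Trajectories}\label{sec:prelim}

\subsection{Regular Lagrangian Flows}

We call a field \emph{smooth} if it is measurable in $t$ and smooth in $z$, with $b$ and $Db$ bounded. Its flow is \emph{$L$-incompressible} if $L^{-1}\le\det DX_t\le L$ for all $t$. We call a field \emph{$L$-admissible} if it is bounded, $A$ and $K$ are finite, and $\int_0^T\|\operatorname{div}b\|_\infty\,dt\le\log L$. Here $D_jb_i$ may be a measure when $i>j$.

A regular Lagrangian flow is a map $X$ for which $t\mapsto X_t(z)$ is an integral curve starting from $z$ for almost every $z$, and $(X_t)_\#m\le Cm$. Admissible fields have such a flow by the following theorem \cite[Section 6]{Ambrosio}.

\begin{thm}\label{thm:amb}
Let $b$ be bounded and periodic, with $b\in L^1_tBV_{\rm loc}$ and $\operatorname{div}b\in L^1_tL^\infty$. Then $b$ has a regular Lagrangian flow $X$, unique up to null sets. If $X^\eta$ is the flow of the spatial mollification of $b$ at scale $\eta$, then $\sup_{t\le T}|X^\eta_t-X_t|\to0$ in measure as $\eta\to0$.
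\end{thm}

\subsection{A Covering Lemma}

We use the Poincar\'e inequality in the following classical form.

\begin{lemma}\label{lem:chain}
There is $C_0=C_0(n)$ such that, for $u\in C^1(\R^n;\R^n)$ and $|z-z'|\le r$,
\[
|u(z)-u(z')|\le C_0\,r\sum_{l\ge0}2^{-l}\Big(\Av_{2^{1-l}r}|Du|(z)+\Av_{2^{1-l}r}|Du|(z')\Big).
\]
\end{lemma}
\begin{proof}
If a ball $B'$ of radius $\rho/2$ lies in $B_\rho(y)$, the Poincar\'e inequality shows that the averages of $u$ over these balls differ by at most $C\rho\,\Av_\rho|Du|(y)$. Sum this bound over the balls $B_{2^{1-l}r}(z)$, $l\ge0$, and over the balls $B_{2^{1-l}r}(z')$, $l\ge1$. Join the two chains using $B_r(z')\subset B_{2r}(z)$.
\end{proof}

The usual next step bounds each average by $M|Du|$ and then integrates in time. We integrate first and take the supremum over radii afterwards. The resulting quantity is a maximal function over tubes. It satisfies a weak $L^1$ bound, because tubes stay disjoint for as long as it is small. Related coverings by cylinders that follow a flow appear in \cite{Yang,BB}.

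\begin{lemma}\label{lem:tube}
Let $b$ be smooth on $I=[t_0,t_1]$, and suppose that its flow $X_t$, started at time $t_0$, is $L$-incompressible. Let $|Db|\le f+h$, where $f,h\ge0$ are bounded, measurable and periodic. There is a periodic Borel set $E$ with
\[
m(E)\le C(n,p,L)\left[\int_I\|f_t\|_1\,dt+\Big(\int_I\|h_t\|_p\,dt\Big)^p\right]
\]
such that, for all $z,z'\notin E$ and $t\in I$,
\[
\tfrac12|z-z'|\le|X_t(z)-X_t(z')|\le2|z-z'|.
\]
\end{lemma}
\begin{proof}
See Supplementary Material \ref{pf:tube}.
\end{proof}

\section{Fields With Triangular BV Structure}\label{sec:main}

\subsection{A Single Time Window}

Lemma \ref{lem:tube} is informative only when $f$ has small mass. A change of coordinates makes the lower triangular blocks small, at the expense of the upper ones. Anisotropic rescaling of this kind goes back to \cite{Bouchut,Ambrosio}, and was used for Lagrangian estimates in \cite{BBC}. For $0<\mu\le1$, put
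\[
\Lambda_\mu z=(z_1,\mu z_2,\dots,\mu^{k-1}z_k),\qquad |z|_\mu=|\Lambda_\mu z|.
\]

\begin{lemma}\label{lem:window}
Let $b$ be smooth on $[0,T]$ with $L$-incompressible flow $X$. For $I=[t_0,t_1]\subset[0,T]$ and $0<\mu\le1$, there is a periodic Borel set $E_{I,\mu}$ with
\begin{equation}\label{eq:window}
m(E_{I,\mu})\le C(n,p,L)\Big[\mu K_I+\big(\mu^{1-k}A_I\big)^p\Big]
\end{equation}
such that, for distinct $z,z'\notin E_{I,\mu}$ and $t\in I$,
\[
\frac12\le\frac{|X_t(z)-X_t(z')|_\mu}{|X_{t_0}(z)-X_{t_0}(z')|_\mu}\le2 .
\]
\end{lemma}
\begin{proof}
The field $\Lambda_\mu b(t,\Lambda_\mu^{-1}\cdot)$ is periodic with respect to $\Lambda_\mu\Gamma$. Its flow from time $t_0$ is $\Lambda_\mu X_tX_{t_0}^{-1}\Lambda_\mu^{-1}$, which is $L^2$-incompressible. The $(i,j)$ block of its gradient is $\mu^{i-j}D_jb_i\circ\Lambda_\mu^{-1}$. Apply Lemma \ref{lem:tube} with
\[
f=\mu\sum_{i>j}|D_jb_i|\circ\Lambda_\mu^{-1},
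\qquad
h=\mu^{1-k}\sum_{i\le j}|D_jb_i|\circ\Lambda_\mu^{-1}.
\]
The map $\Lambda_\mu$ preserves normalized measures and norms. Let $E_{I,\mu}$ be the preimage of the exceptional set under $\Lambda_\mu X_{t_0}$. This increases its measure by at most a factor $L$.
\end{proof}

\subsection{The Main Estimate}

When a window is halved, so are $A_I$ and $K_I$, for a suitable choice of the midpoint. We then also decrease $\mu$ slightly, so that both terms in \eqref{eq:window} fall by a factor greater than two. A typical point is therefore exceptional for only finitely many dyadic windows, and each of these costs a bounded factor in distortion.

\begin{thm}\label{thm:main}
Let $b$ be $L$-admissible, or smooth with $L$-incompressible flow, and let
\[
1\le q<\frac{pk}{p(k-1)+1}.
\]
There is a periodic Borel function $g:\R^n\to[0,\infty]$ for which \eqref{eq:two} holds and
\begin{equation}\label{eq:main}
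\|g\|_q\le C(n,p,q,L)\,(1+A)^{1/k}(1+A+K)^{1-1/k}.
\end{equation}
In particular, $\|g\|_1\le C(1+A+K)$.
\end{thm}
\begin{proof}
See Supplementary Material \ref{pf:main}.
\end{proof}

\subsection{Mixing and Stability}

Take $\Gamma=\Z^n$, and let $H$ be the set of points whose first scalar coordinate lies in $[0,\frac12)$ modulo one. Fix $0<\kappa<\frac12$. Following \cite{Bressan}, we say that $X_T$ \emph{mixes at scale $\varepsilon$} if every ball $B$ of radius $\varepsilon$ satisfies
\[
\kappa|B|\le|B\cap X_T(H)|\le(1-\kappa)|B|.
\]

\begin{thm}\label{thm:mix}
Let $b$ be smooth with $L$-incompressible flow. If $X_T$ mixes at scale $\varepsilon$, then
\[
\log(1/\varepsilon)\le C(n,p,L,\kappa)\,(1+A)^{1/k}(1+A+K)^{1-1/k}.
\]
\end{thm}
\begin{proof}
See Supplementary Material \ref{pf:mix}.
\end{proof}

To recover the form conjectured by Bressan, fix a smooth periodic map $\chi$ and consider the fields $b=(a(t)\chi(v),F(t,x))$. They are divergence free, and $A+K\le C_\chi\int_0^T\|Db\|_1\,dt$. Thus, for all sufficiently small $\varepsilon$, mixing at scale $\varepsilon$ requires
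\[
\int_0^T\|Db\|_1\,dt\ge c\log(1/\varepsilon),
\]
where $c>0$ and the threshold for $\varepsilon$ depend only on $n$, $\kappa$ and $\chi$.

Our class is closed under adding a parameter as a new first block. Such extended systems were used by Le Bris and Lions \cite{LBL} to study differentiability. Here they turn Theorem \ref{thm:main} into a stability estimate.

\begin{thm}\label{thm:stab}
Let $b,b'$ be $L$-admissible with flows $X,X'$, and let $\delta>0$ satisfy $\int_0^T\|b-b'\|_1\,dt\le\delta$. Then
\[
\int\log\Big(1+\frac1\delta\sup_{t\le T}|X_t-X'_t|\Big)\,dm
\le C(n,p,L)\big(1+A(b)+A(b')+K(b)+K(b')\big).
\]
\end{thm}
\begin{proof}
See Supplementary Material \ref{pf:stab}.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Newton's Equation}\label{ex:newton}

Let $F(t,x)$ be bounded and periodic in $x\in\R^d$, with $K=\int_0^T\|D_xF\|_1\,dt$ finite. Fix $R>0$. Let $\chi$ act on each coordinate as the triangle wave of period $4R$ that equals the identity on $[-R,R]$. Trajectories of $(\chi(v),F(t,x))$ solve $\ddot x=F(t,x)$ as long as $|v|\le R$. This field is divergence free, with $k=2$ and $A=\sqrt d\,T$ for every $p$. Theorem \ref{thm:main} gives
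\[
\|g\|_q\le C(d,q)\sqrt{(1+T)(1+T+K)}\qquad\text{for every }1\le q<2,
\]
uniformly in $R$.

If $F=-\nabla U$ is steady, the right-hand side is at most $C(1+T)\sqrt{1+\|D^2U\|_1}$. In this case almost every trajectory with $\frac12|v|^2+U(x)-\min U<\frac12R^2$ initially satisfies $|v|<R$ for all time. Indeed, the mollified flows conserve the mollified energy, and Theorem \ref{thm:amb} applies.

Magnetic forces are also covered. For $d=3$ and bounded fields $E,B\in L^1_tBV_x$, the field $(\chi(v),E+\chi(v)\times B)$ is divergence free and admissible.

\subsection{Alternating Shears}\label{ex:sharp}

The square root is attained by piecewise linear shears, of the type studied in \cite{ELM}. Let $\Gamma=\Z^2$, $w(s)=\operatorname{dist}(s,\Z)$, and $\alpha,\beta>0$ with $\alpha\beta=9$. Apply $(0,\beta w(x))$ and then $(\alpha w(v),0)$, each for unit time, and repeat this $\ell$ times. Then $A=\ell\alpha$, $K=\ell\beta$ and $\sqrt{AK}=3\ell$.

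Write a tangent vector as $(\xi,3\zeta/\alpha)$. The two steps act by $\zeta\mapsto\zeta\pm3\xi$ and then $\xi\mapsto\xi\pm3\zeta$. Together they preserve the cone $|\zeta|\le|\xi|$, and on this cone they multiply $|\xi|$ by at least five. Hence the operator norm of $DX_T$ is at least $5^\ell$ almost everywhere.

Suppose that $g$ satisfies \eqref{eq:two}. The set $\{g\le2\|g\|_1\}$ has positive measure, so it has a density point near which $X_T$ is affine. Therefore $5^\ell\le e^{4\|g\|_1}$, that is,
\[
\|g\|_1\ge\frac{\log5}{12}\sqrt{AK}.
\]
This matches \eqref{eq:main} for $k=2$ when $1\le A\le K$.

\subsection{Moreau--Yosida Regularization}

Let $U:\R^d\to\R$ be convex and $G$-Lipschitz, and let
\[
U_\lambda(x)=\min_y\big\{U(y)+|x-y|^2/(2\lambda)\big\}.
\]
The function $U_\lambda$ is convex, $G$-Lipschitz and $C^{1,1}$. It satisfies $\partial_\lambda U_\lambda=-\frac12|\nabla U_\lambda|^2$, so $\partial_\lambda\nabla U_\lambda=-D^2U_\lambda\nabla U_\lambda$. On any ball $B$ we have $\int_B|D^2U_\lambda|\le\int_B\Delta U_\lambda\le G|\partial B|$. Integrating in $\lambda$ gives
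\[
\int_B|\nabla U_\lambda-\nabla U|\le\lambda G^2|\partial B|.
\]

Fix $T$ and a bounded set $\Omega$ of initial data. Choose $R$ so that all curves from $\Omega$ with $|\ddot x|\le G$ satisfy $|x|,|\dot x|<R$ up to time $T$. Cut off both forces between radii $R$ and $2R$, and extend them periodically. Using $\chi$ from Example \ref{ex:newton}, we obtain divergence-free fields with $A$ and $K$ bounded uniformly in $\lambda$. By Theorem \ref{thm:stab}, their flows satisfy
\[
\int_\Omega\log\Big(1+\frac1\lambda\sup_{t\le T}|X_t-X_t^\lambda|\Big)\,dz\le C(d,G,T,\Omega).
\]
Thus the regularized Hamiltonian dynamics has error at most $e^{C/\eta}\lambda$ outside a set of initial data of measure $\eta$, whatever the singularities of $U$.

\section{Discussion}\label{sec:disc}

\emph{Role of the triangular structure:} Lemma \ref{lem:tube} holds for any field. Without the factor $\mu$ in \eqref{eq:window}, however, every generation of dyadic windows contributes the same amount to our bound, and the sum diverges. The argument therefore gives no mixing bound when opposite off-diagonal blocks are both merely measures.

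\emph{Time dependence:} Only the time integrals $A$ and $K$ enter the estimates. The force may oscillate arbitrarily fast or concentrate into short kicks. We use no averaging in the velocity variable.

\emph{Integrability:} The function $g$ lies in $L^q$ for some $q>1$, although part of $Db$ is only a measure. For incompressible fields, the flow map therefore satisfies the regularity assumption of \cite{BCJ}, under which Lyapunov exponents and entropy are studied there. We do not know whether the range of $q$ in Theorem \ref{thm:main} is optimal.

\section{Conclusion}\label{sec:concl}

Newtonian flows with BV forces obey the same kind of exponential bounds as Sobolev flows: typical trajectories separate at most exponentially, mixing has logarithmic cost, and perturbations of the field have a linear effect. The same holds whenever the non-Sobolev part of the gradient is strictly lower triangular in a fixed splitting.

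\appendix
\section{Supplementary Material - Proofs}\label{app}

\subsection{Proof of Lemma \ref{lem:tube}}\label{pf:tube}

Put $c=1/(32C_0)$. We may assume that $\int_I\|f_t\|_1\,dt\le c/4$, since otherwise $E=\R^n$ satisfies the statement with $C\ge4/c$.

\emph{Step 1: the $L^p$ part.} For periodic $u$ we have $\|Mu\|_p\le C(n,p)\|u\|_p$, independently of the lattice. To see this, restrict the radii to $r\le r_*$ and apply the Euclidean maximal inequality to $u1_{B_{R+r_*}}$. Divide the resulting bound on $p$th powers by $|B_R|$, let $R\to\infty$, and then let $r_*\to\infty$. Define
\[
E_h=\Big\{z:\int_IMh_s(X_s(z))\,ds>c\Big\}.
\]
The inequalities of Chebyshev and Minkowski, together with the Jacobian bound, give
\begin{equation}\label{eq:Eh}
m(E_h)\le C(n,p)\,L\Big(\int_I\|h_s\|_p\,ds\Big)^p .
\end{equation}

\emph{Step 2: stopping times.} Set
\[
S_r(z,t)=\int_{t_0}^t\Av_rf_s(X_s(z))\,ds,\qquad S(z,t)=\sup_{r>0}S_r(z,t).
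\]
Since $f$ is bounded, $S$ is Lipschitz and nondecreasing in $t$, and lower semicontinuous in $z$. Let
\[
\tau(z)=\max\{t\in I:S(z,t)\le c\},\qquad E_f=\{z:S(z,t_1)>c\}.
\]
Outside $E_f$ we have $\tau=t_1$. On $E_f$ we have $S(z,\tau(z))=c$.

We claim that, if $z,z'\notin E_h$ and $t\le\min\{\tau(z),\tau(z')\}$, then
\begin{equation}\label{eq:pair}
\big|(X_t(z)-X_t(z'))-(z-z')\big|\le\tfrac12|z-z'|.
\end{equation}
Let $\rho=|z-z'|>0$. For every radius $r$,
\[
\int_{t_0}^t\Av_r|Db_s|(X_s(z))\,ds\le S(z,t)+\int_IMh_s(X_s(z))\,ds\le2c,
\]
and the same bound holds for $z'$. As long as the trajectories remain within distance $2\rho$, apply Lemma \ref{lem:chain} with the fixed radius $2\rho$ and integrate in time. The left-hand side of \eqref{eq:pair} is then at most
\[
C_0\cdot2\rho\sum_{l\ge0}2^{-l}\cdot4c=\rho/2 .
\]
Their distance is therefore at most $3\rho/2$, so it cannot reach $2\rho$ before the first of the two stopping times. This proves \eqref{eq:pair}. In particular, the asserted distortion bound holds outside $E=E_f\cup E_h$.

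\emph{Step 3: covering.} By periodicity, there is $r_0=r_0(\Gamma)$ such that $\Av_rf_s\le2\|f_s\|_1$ for $r\ge r_0$. For these radii, $S_r\le c/2$. Hence every $z\in E_f$ has a radius $r(z)<r_0$ with
\begin{equation}\label{eq:heavy}
S_{r(z)}(z,\tau(z))>c/2 .
\end{equation}
Fix $R$, and apply Vitali's covering lemma to the balls $B_{2r(z)}(z)$ with $z\in(E_f\setminus E_h)\cap B_R$. We obtain countably many disjoint balls $B_{2r_i}(y_i)$, where $r_i=r(y_i)$, such that the balls $B_{10r_i}(y_i)$ cover this set. Consider the tubes
\[
\mathcal T_i=\{(s,y):t_0\le s\le\tau(y_i),\ |y-X_s(y_i)|<r_i\}.
\]
If $i\ne j$ and $s\le\min\{\tau(y_i),\tau(y_j)\}$, then \eqref{eq:pair} gives
\[
|X_s(y_i)-X_s(y_j)|\ge\tfrac12|y_i-y_j|\ge r_i+r_j .
\]
Thus the tubes are pairwise disjoint. They lie in $I\times B_{R+R_0}$, where $R_0=r_0+|I|\sup|b|$. By \eqref{eq:heavy}, $\int_{\mathcal T_i}f>\frac c2|B_{r_i}|$. It follows that
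\[
|(E_f\setminus E_h)\cap B_R|\le10^n\sum_i|B_{r_i}|
\le\frac{2\cdot10^n}{c}\int_I\int_{B_{R+R_0}}f\,dy\,ds .
\]
Dividing by $|B_R|$ and letting $R\to\infty$ gives
\[
m(E_f\setminus E_h)\le\frac{2\cdot10^n}{c}\int_I\|f_s\|_1\,ds .
\]
Together with \eqref{eq:Eh}, this proves the lemma. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{pf:main}

We first treat a smooth field with $L$-incompressible flow.

\emph{Step 1: windows and norms.} Put
\[
\bar A=1+A,\qquad\bar K=1+A+K,\qquad
\Theta=\bar A^{1/k}\bar K^{1-1/k},\qquad N=\lceil\Theta\rceil .
\]
Then $\bar A\le\Theta\le N\le2\Theta$. The function
\[
\phi(t)=\frac{A_{[0,t]}}{\bar A}+\frac{K_{[0,t]}}{\bar K}+\frac tT
\]
is continuous and strictly increasing, with $\phi(T)\le3$. For $\nu\ge0$, divide $[0,T]$ into $N2^\nu$ intervals on which $\phi$ has equal increments, and call them the windows of generation $\nu$. Each is the union of two windows of the next generation, its children. A window $I$ of generation $\nu$ satisfies
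\[
A_I\le\frac{3\bar A}{N2^\nu},\qquad K_I\le\frac{3\bar K}{N2^\nu}.
\]
Define
\[
\gamma=\frac{p-1}{p(k-1)+1},\qquad
\mu_\nu=\Big(\frac{\bar A}{N}\Big)^{1/(k-1)}2^{-\gamma\nu}\le1 .
\]
These choices give
\[
(k-1)\gamma<1,\qquad
p\big(1-(k-1)\gamma\big)=1+\gamma=\frac{pk}{p(k-1)+1},\qquad
\frac{\mu_0\bar K}{N}=\Big(\frac\Theta N\Big)^{k/(k-1)}\le1 .
\]
Consequently, for a window $I$ of generation $\nu$,
\begin{equation}\label{eq:gain}
\mu_\nu K_I\le3\cdot2^{-(1+\gamma)\nu},\qquad
\big(\mu_\nu^{1-k}A_I\big)^p\le3^p\,2^{-(1+\gamma)\nu}.
\end{equation}
Moreover, for every vector $y$,
\begin{equation}\label{eq:norms}
\tfrac12|y|_{\mu_\nu}\le|y|_{\mu_{\nu+1}}\le|y|_{\mu_\nu},
\qquad N^{-1}|y|\le|y|_{\mu_0}\le|y| .
\end{equation}

\emph{Step 2: counting bad windows.} Call a window $I$ of generation $\nu$ \emph{bad for $z$} if $z\in E_{I,\mu_\nu}$. Let $\beta_\nu(z)$ be the number of such windows, and let $\beta=\sum_\nu\beta_\nu$. By Lemma \ref{lem:window} and \eqref{eq:gain},
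\[
0\le\beta_\nu\le N2^\nu,\qquad \|\beta_\nu\|_1\le CN2^{-\gamma\nu}.
\]
Hence
\[
\|\beta_\nu\|_q\le\|\beta_\nu\|_\infty^{1-1/q}\|\beta_\nu\|_1^{1/q}
\le CN\,2^{-(1+\gamma-q)\nu/q}.
\]
Since $q<1+\gamma$, these bounds are summable, and $\|\beta\|_q\le CN$. Thus $g=N+2\beta$ satisfies \eqref{eq:main}.

\emph{Step 3: the two-point estimate.} Fix $z\ne z'$. We may assume that $\beta(z)$ and $\beta(z')$ are finite. Start from the $N$ windows of generation zero, and repeatedly replace a window by its children if it is bad for $z$ or for $z'$. The number $J$ of replacements is at most $\beta(z)+\beta(z')$. The procedure therefore ends with a partition of $[0,T]$ into $N+J$ windows, none of which is bad for either point.

Write $Y_t=X_t(z)-X_t(z')$. For a window $I=[t_0,t_1]$ of generation $\nu$, set
\[
\Delta(I)=\sup_{t\in I}\left|\log\frac{|Y_t|_{\mu_\nu}}{|Y_{t_0}|_{\mu_\nu}}\right| .
\]
Lemma \ref{lem:window} gives $\Delta(I)\le\log2$ for each window of the final partition. If $I$ has children $I'$ and $I''$, the first part of \eqref{eq:norms} gives
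\[
\Delta(I)\le\log2+\Delta(I')+\Delta(I'').
\]
Applying this at each replacement, we find that the sum of $\Delta(I)$ over generation zero is at most $(N+2J)\log2$. The second part of \eqref{eq:norms} now yields, for all $t\le T$,
\[
\left|\log\frac{|Y_t|}{|Y_0|}\right|\le\log N+(N+2J)\log2\le2N+2J\le g(z)+g(z').
\]
This is \eqref{eq:two}.

\emph{Step 4: admissible fields.} It suffices to consider $q>1$. Mollification in space does not increase $A$, $K$ or the bound on the divergence. The mollified flows are therefore $L$-incompressible, and Steps 1--3 apply to them uniformly. By Theorem \ref{thm:amb}, a sequence $X^{(l)}$ of these flows converges to $X$, uniformly in time, at almost every point.

The corresponding functions $g_l$ are bounded in $L^q$. By weak compactness and Mazur's lemma, there are finite convex combinations of the tails $(g_j)_{j\ge l}$ that, along a subsequence, converge almost everywhere and in $L^q$ to a function $g$. This function satisfies \eqref{eq:main}. Take the same convex combinations of the inequalities
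\[
\pm\log\frac{|X^{(j)}_t(z)-X^{(j)}_t(z')|}{|z-z'|}\le g_j(z)+g_j(z')
\]
and pass to the limit. This proves \eqref{eq:two} for $z,z'$ outside a periodic Borel null set, on which we put $g=\infty$. \qed

\subsection{Proof of Theorem \ref{thm:mix}}\label{pf:mix}

Let $g$ be given by Theorem \ref{thm:main} with $q=1$, and put $\lambda=16L^2\|g\|_1/\kappa$. Let $H_1\subset H$ consist of the points whose first scalar coordinate lies in $[\frac18,\frac38]$ modulo one. Then $m(H_1)=\frac14$, and $H_1$ is at distance $\frac18$ from the complement of $H$.

Choose $y$ uniformly in a period cell and, independently, $\xi$ uniformly in $B_\varepsilon(0)$. The Jacobian bound and the mixing assumption give
\[
\mathbb P\big(y\in X_T(H_1),\ y+\xi\notin X_T(H)\big)\ge\frac{\kappa}{4L}.
\]
Both $y$ and $y+\xi$ are uniform modulo $\Z^n$. The probability that one of them lies in $X_T(\{g>\lambda\})$ is therefore at most $2L\|g\|_1/\lambda=\kappa/(8L)$. Hence there are $z\in H_1$ and $z'\notin H$ with $g(z),g(z')\le\lambda$ and $|X_T(z)-X_T(z')|<\varepsilon$. By \eqref{eq:two}, $\varepsilon\ge e^{-2\lambda}/8$. The result follows from \eqref{eq:main}. \qed

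\subsection{Proof of Theorem \ref{thm:stab}}\label{pf:stab}

Mollification preserves the hypotheses and does not increase the right-hand side. By Theorem \ref{thm:amb} and Fatou's lemma, we may assume that $b$ and $b'$ are smooth.

Choose a smooth function $\theta:\R\to[0,1]$ of period $4\delta$ that equals zero on $[0,\delta]$, equals one on $[2\delta,3\delta]$, and is monotone on the two remaining intervals. Then $\|\theta'\|_1=1/(2\delta)$. On $\R\times\R^n$, with lattice $4\delta\Z\times\Gamma$, consider
\[
\widetilde b(t,\sigma,z)=\big(0,\ (1-\theta(\sigma))\,b(t,z)+\theta(\sigma)\,b'(t,z)\big).
\]
Use $k+1$ blocks, with $\sigma$ as the first. All nonzero derivatives in $\sigma$ then lie strictly below the diagonal, so
\[
A(\widetilde b)\le A(b)+A(b'),\qquad K(\widetilde b)\le K(b)+K(b')+k/2 .
\]
The flow of $\widetilde b$ fixes $\sigma$. On each slice it is the flow of a convex combination of $b$ and $b'$, so it is $L$-incompressible. Let $\widetilde g$ be given by Theorem \ref{thm:main} with $q=1$. The constant in that theorem does not depend on the lattice, and hence does not depend on $\delta$.

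For $\sigma\in[0,\delta]$ and $\sigma'\in[2\delta,3\delta]$, the trajectories from $(\sigma,z)$ and $(\sigma',z)$ are $(\sigma,X_t(z))$ and $(\sigma',X'_t(z))$. Their initial distance is at most $3\delta$. Thus \eqref{eq:two} gives
\[
\log\Big(1+\frac1\delta\sup_{t\le T}|X_t(z)-X'_t(z)|\Big)
\le\log4+\widetilde g(\sigma,z)+\widetilde g(\sigma',z).
\]
Average over $z$ and over $\sigma,\sigma'$ in their two intervals. The right-hand side is then at most $\log4+4\|\widetilde g\|_1$, and \eqref{eq:main} completes the proof. \qed

\end{document}
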